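\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Mb}{\overline{\M}}
\newcommand{\Nb}{\overline{\N}}
\newcommand{\Mh}{\widehat{\M}}
\newcommand{\Nh}{\widehat{\N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
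\newcommand{\cV}{\mathcal{V}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\FS}{\mathrm{FS}}

\begin{document}

\title{The $L^2$ completion of the space of Hermitian--Yang--Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The irreducible Hermitian--Yang--Mills connections on a vector bundle over a projective manifold form a moduli space $\M$, in general noncompact, which carries a natural $L^2$ K\"ahler metric. Its Donaldson--Uhlenbeck compactification $\Mb$ is obtained by adjoining singular connections and bubbling cycles. This paper determines the metric completion of $\M$, in every rank and dimension, and so answers a question of Greb, Sibley, Toma and Wentworth for the $L^2$ metric.

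It is proved that every component of $\M$ has finite diameter, and that the completion of the smooth locus of $\M$ is homeomorphic to the normalization of $\Mb$. The completion of $\M$ itself is obtained from $\Mb$ by separating the finitely many local components of $\M$ at each boundary point, and an example shows that this separation cannot be omitted. The proofs combine a localization formula for the K\"ahler form with estimates on the vortex moduli space of an auxiliary gauged linear sigma model.

On algebraic surfaces with Hodge metrics, these results establish the finite diameter conjecture of Groisser, Parker and Donaldson for instantons, and give the precise form in which Donaldson's conjecture on the completion holds.
\end{abstract}

\noindent MSC2020: {\tt 53C07; 58D27, 14J60, 32G13}

\section{Introduction}

The Hermitian--Yang--Mills (HYM) equations extend the instanton equations to K\"ahler manifolds of any dimension. They are first order equations whose solutions minimize the Yang--Mills energy, and they can be classified by algebraic geometry. The space of solutions also has a Riemannian geometry, defined by the kinetic energy of slowly varying fields. This geometry is much less accessible than the complex structure, because it depends on the solutions themselves.

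We shall work with the following data:
\begin{enumerate}
\item a connected projective manifold $X\subset\PP^{n'}$ of dimension $n\ge2$;
\item any K\"ahler form $\omega$ in the class $c_1(\cO_X(1))$;
\item a Hermitian vector bundle $E\to X$ of rank $r\ge2$, with a fixed HYM connection on $\det E$, which defines a holomorphic line bundle $\cJ$.
\end{enumerate}
A unitary connection $A$ on $E$, inducing the given one on $\det E$, is HYM if
\begin{equation}\label{HYM}
F_A^{0,2}=0,\qquad \frac{\ri}{2\pi}F_A\wedge\omega^{n-1}=\lambda\,\omega^n\,\mathrm{id}_E
\end{equation}
for a constant $\lambda$. Let $\M$ be the set of gauge equivalence classes of irreducible solutions. By the theorem of Donaldson and Uhlenbeck--Yau \cite{Don85,Don87,UhlYau}, $\M$ is the moduli space of slope stable holomorphic structures on $E$ with determinant $\cJ$. We regard it as a reduced quasi-projective scheme, and write $\cE_x$ for the bundle corresponding to $x\in\M$. The \emph{$L^2$ distance} is
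\begin{equation}\label{dist}
d(x,x')=\inf\int_0^1\|\dot A_t\|_{L^2}\,\rd t\ \in[0,\infty],
\end{equation}
where $A_t$ ranges over piecewise smooth paths of irreducible solutions from a representative of $x$ to one of $x'$. The underlying infinitesimal structure is the $L^2$ (or Weil--Petersson) metric, which is K\"ahler.

In general $\M$ is noncompact. A sequence of solutions may tend to a reducible one, its curvature may concentrate along a cycle of complex codimension two, and for $n\ge3$ the limit may have nonremovable singularities \cite{Tia,BanSiu}. Adjoining all such limits produces the Donaldson--Uhlenbeck compactification $\Mb$. One would like to know whether these limits lie at finite distance, and whether they are exactly the points of the metric completion.

For instantons on a four-manifold these questions are classical. Groisser and Parker \cite{GroPar87,GroPar89} and Donaldson conjectured that the moduli space has finite volume and diameter, and Donaldson \cite{Don89} conjectured that its $L^2$ completion is Uhlenbeck's compactification; see the account in \cite{Fee}. Groisser and Parker treated charge one instantons on definite manifolds. Feehan \cite{Fee} proved finiteness of volume and diameter, and announced the identification of the completion, for generic metrics on simply connected manifolds. He assumes that the group is ${\rm SU}(2)$ or ${\rm SO}(3)$ and $b^+=0$, or that it is ${\rm SO}(3)$ and $w_2\neq0$. These works rest on explicit parametrizations of the ends of the moduli space, which are not available in higher dimensions.

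In the algebraic setting, Li \cite{LiJ} gave $\Mb$ a complex structure for $n=2$, and Greb, Sibley, Toma and Wentworth \cite{GSTW} did so for all $n$. Among the open questions in the introduction of \cite{GSTW} is whether $\Mb$ is the completion of $\M$ for an appropriate metric. The authors cite \cite{Don89} for a four-dimensional result of this kind, and point to the lack of information about neighbourhoods of ideal connections as the obstacle to extending it. Concerning the $L^2$ metric in higher dimensions, Biswas and Schumacher \cite{BisSch} showed that its K\"ahler form extends to a compactification as a closed positive current. This does not control lengths: the complete Poincar\'e metric near a puncture extends in the same way.

In this article we determine the $L^2$ completion for all data 1--3. We prove that the completion of the smooth locus of $\M$ is homeomorphic to the normalization of $\Mb$. We also prove that the completion of $(\M,d)$ is compact and maps onto $\Mb$, with one point over $\xi\in\Mb$ for each of the finitely many local components of $\M$ at $\xi$. No genericity, smoothness or coprimality assumption is made.

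Our use of a flux to bound lengths is suggested by the study of vortex-antivortex pairs by Rom\~ao and Speight \cite{RomSpe}. They use a localization formula, descended from those of Strachan and Samols \cite{Str,Sam}, to express an $L^2$ metric through the derivative of a single flux. Power-law estimates for this flux then show that the boundary is at finite distance. They also propose, following Baptista \cite{BapL2}, to study the boundary inside the moduli space of a gauged linear sigma model (GLSM), where sections are allowed to have common zeros. Both constructions have analogues here. Our K\"ahler form localizes on a curve in $X$, and the role of the flux is played by the $L^2$ area of a small holomorphic disk. To estimate it we regard a bundle as a map to a Grassmannian, and such a map as a vortex of a GLSM. Bubbling is then recorded by common zeros of sections, and no model for the ends of $\M$ is needed.

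The paper is arranged as follows. Section~\ref{sec:HYM} collects the facts we need about $\Mb$ and the $L^2$ metric. The localization formula is derived in Section~\ref{sec:loc}, and the main estimate, on the GLSM moduli space, in Section~\ref{sec:GLSM}. Section~\ref{sec:geom} contains the principal results: compactness of the completion (Theorem~\ref{thm:compact}) and its identification (Theorems~\ref{thm:N} and~\ref{thm:M}). Section~\ref{sec:surf} draws the consequences for instantons on algebraic surfaces. The conjectures for general Riemannian four-manifolds are outside the scope of our method.

\section{HYM connections and their limits}\label{sec:HYM}

We write $\ddc=\frac{\ri}{2\pi}\partial\bar\partial$, and a superscript $\circ$ denotes the trace-free part. For a unitary connection $A$, set
\begin{equation}\label{kappa}
\kappa(A):=\frac1{8\pi^2}\tr(F_A^\circ\wedge F_A^\circ)=-\mathrm{ch}_2(A)+\frac1{2r}c_1(A)^2 .
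\end{equation}
If $A$ is the Chern connection of a metric $h$ on a holomorphic bundle, we also write $\kappa(h)$, and we call $h$ HYM when $A$ is. The form $\kappa$ is unchanged by twisting with a Hermitian line bundle.

Let $\M^{\rm G}$ be the closure of $\M$ in the projective moduli space of Gieseker semistable sheaves \cite{HuyLeh}. The following statement gathers what we use from \cite{GSTW} (the two main theorems and Section~3), which builds on \cite{Tia,BanSiu}.

\begin{theorem}[\cite{GSTW}]\label{thm:GSTW}
$\Mb$ is a compact Hausdorff reduced complex space with the following properties.
\begin{enumerate}
\item[{\rm(i)}] It contains the weak normalization of $\M$ as a dense Zariski open subset. This inclusion extends to a holomorphic surjection from the weak normalization of $\M^{\rm G}$.
\item[{\rm(ii)}] Its points are represented by pairs $(A,\cC)$. Here $\cC$ is an effective cycle of codimension two, and $A$ is a finite energy HYM connection defined outside an analytic set $Z\supset|\cC|$ of codimension at least two. The holomorphic bundle defined by $A$ extends to a polystable reflexive sheaf $\cE_A$ of rank $r$ and determinant $\cJ$. The point is determined by $\cC$ and the isomorphism class of $\cE_A$. The sheaves $\cE_A$ form a bounded family.
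\item[{\rm(iii)}] If $[A_i]\in\M$ converges to $(A,\cC)$, then, after passing to a subsequence and changing gauge, $A_i\to A$ smoothly on compact subsets of $X\setminus Z$, and $\kappa(A_i)\to\kappa(A)+[\cC]$ as currents.
\end{enumerate}
\end{theorem}

Weak normalization is a homeomorphism, and holomorphic maps from manifolds lift to it. We shall therefore simply write $\M\subset\Mb$. Note that $\Mb$ is metrizable.

\subsection{The $L^2$ metric and Donaldson's functional}

A holomorphic map from a manifold $S$ to $\M$ is induced, locally on $S$, by a bundle on $X\times S$ with determinant $\cJ$. The fibrewise HYM metrics with fixed determinant form a smooth metric $h$ on this bundle. After multiplying the $L^2$ norm by a constant, once and for all, the pullback to $S$ of the $L^2$ K\"ahler form is the fibre integral \cite{SchTom,BisSch}
\begin{equation}\label{Omega}
\Omega=\int_X\kappa(h)\wedge\omega^{n-1}.
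\end{equation}
A piecewise smooth path in $S$ lifts to a path of HYM connections orthogonal to the gauge orbits. The length of this lift in (\ref{dist}) is the length of the path with respect to $\Omega$.

For any metric $h$ on a holomorphic bundle over $X$, define the endomorphism $K(h)$ by $\frac{\ri}{2\pi}F_h\wedge\omega^{n-1}=K(h)\,\omega^n$. Functions on $X$ are always integrated against $\omega^n$. If $s$ is $h$-self-adjoint and $h_t=h\re^{ts}$, the trace-free version of Donaldson's functional is
\[
\cD(h_1,h_0):=\int_0^1\!\!\int_X\tr\big(K(h_t)^\circ s\big)\,\rd t .
\]
We shall need three of its standard properties \cite{Don85,Don87}.

\begin{proposition}\label{prop:Don}
\begin{enumerate}
\item[{\rm(i)}] $\cD(h'',h)=\cD(h'',h')+\cD(h',h)$.
\item[{\rm(ii)}] There is a constant $c_n>0$ such that $\frac{\rd}{\rd t}\int_X\tr(K(h_t)s)=c_n\int_X|\bar\partial s|^2_{h_t}$. The same holds with $K^\circ$ and $s^\circ$ in place of $K$ and $s$.
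\item[{\rm(iii)}] For two metrics on a holomorphic bundle over $X\times S$,
\[
\int_X\big(\kappa(h')-\kappa(h)\big)\wedge\omega^{n-1}=\ddc\,\cD(h',h)\quad\text{on }S.
\]
\end{enumerate}
\end{proposition}

By (ii) and Taylor's formula,
\begin{equation}\label{Taylor}
\cD(h\re^s,h)=\int_X\tr\big(K(h)^\circ s\big)+c_n\int_0^1(1-t)\int_X\big|\re^{ts/2}(\bar\partial s^\circ)\re^{-ts/2}\big|_h^2\,\rd t .
\end{equation}
In particular $\cD(h',h)\ge0$ whenever $h$ is HYM.

\section{Localization on a curve}\label{sec:loc}

A general curve in $X$ misses the singularities of a given ideal connection. By moving the integral (\ref{Omega}) onto such a curve we obtain a K\"ahler potential that is well behaved at the corresponding point of $\Mb$. The use of restriction and of determinants in this context goes back to Donaldson \cite{Don85,Don87}, and its algebraic counterpart is the basis of \cite{LiJ}.

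\begin{proposition}\label{prop:loc}
Every $\xi\in\Mb$ has an open neighbourhood $U$ and a bounded function $\varphi:U\cap\M\to\RR$ such that
\begin{enumerate}
\item[{\rm(i)}] for every holomorphic map from a manifold to $U\cap\M$, the pullback of $\varphi$ is smooth and satisfies $\ddc\varphi=\Omega$;
\item[{\rm(ii)}] $\varphi(x)$ has a finite limit as $x\to\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi=(A,\cC)$, and let $\Sigma$ be the intersection of $X$ with $n-1$ general hypersurfaces of large degree $k$. This is a smooth connected curve disjoint from $Z$, and $\cE_A|_\Sigma$ is semistable by Flenner's restriction theorem \cite[\S7.1]{HuyLeh}. By Faltings' criterion \cite{Fal}, there is a nonzero vector bundle $\cF$ on $\Sigma$ such that $\cE_A\otimes\cF$ has no cohomology. Fix metrics on $\cF$ and $\Sigma$.

Invertibility of an elliptic operator is an open condition. So by Theorem~\ref{thm:GSTW}(iii), the $\bar\partial$-operator of $\cE_x|_\Sigma\otimes\cF$ is invertible for all $x\in\M$ in some neighbourhood $U$ of $\xi$. Let $\tau(x)$ be the logarithm of the zeta-regularized determinant of $\bar\partial^*\bar\partial$, computed with the restriction of the HYM metric of $\cE_x$. In a holomorphic family over $S$, the function $\tau$ is smooth, and the curvature formula of Quillen and Bismut--Gillet--Soul\'e \cite{Qui,BGS} gives
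\[
\ddc\tau=\int_\Sigma\big[\mathrm{ch}(h)\,\mathrm{ch}(\cF)\,\mathrm{Td}(\Sigma)\big]^{(2,2)}=-\rk\cF\int_\Sigma\kappa(h).
\]
The second equality holds because $c_1(h)$, restricted to $\Sigma\times S$, is pulled back from $\Sigma$.

Next choose a Green current for $\Sigma$, that is, a real $(n-2,n-2)$-current $\mathfrak g$ on $X$, smooth outside $\Sigma$, with $k^{n-1}\omega^{n-1}=[\Sigma]+\ddc\mathfrak g$. Since $\kappa(h)$ is closed, (\ref{Omega}) becomes the localization formula
\begin{equation}\label{locform}
k^{n-1}\Omega=\int_\Sigma\kappa(h)+\ddc\int_X\mathfrak g\wedge\kappa(h).
\end{equation}
The last integral is a function on $S$ and involves only the restriction of $\kappa(h)$ to the fibres. Hence (i) holds for
\[
\varphi(x):=k^{1-n}\left(\int_X\mathfrak g\wedge\kappa(A_x)-\frac{\tau(x)}{\rk\cF}\right),
\]
where $A_x$ represents $x$.

Let $x_i\to\xi$, and pass to a subsequence as in Theorem~\ref{thm:GSTW}(iii). The connections converge smoothly near $\Sigma$, so $\tau(x_i)$ converges to the corresponding quantity for $A$. Using a cutoff, write $\mathfrak g$ as the sum of a current supported near $\Sigma$ and a smooth form. The pairing of the first with $\kappa(A_{x_i})$ converges by smooth convergence, and that of the second by convergence of currents. The limit of $\varphi(x_i)$ thus obtained depends only on $\xi$. This proves (ii), and $\varphi$ is bounded once $U$ is shrunk.
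\end{proof}

\section{Estimates from a gauged linear sigma model}\label{sec:GLSM}

Proposition~\ref{prop:loc} gives no rate of convergence, and a rate is needed in order to bound lengths. We obtain one on an auxiliary space.

By boundedness there is $m_0$ such that, for $m\ge m_0$, every sheaf $\cE_A(m)$ from Theorem~\ref{thm:GSTW}(ii) is globally generated and has no higher cohomology. We fix a large $m$, to be specified in Lemma~\ref{lem:codim}. Give $\cO_X(1)$ a metric with Chern form $\omega$. We may assume that $L:=\cJ(rm)$ is very ample and that its induced metric $h_L$ has positive Chern form $\theta$. Let $V$ be a Hermitian vector space of dimension $\chi(E(m))$, and put
\[
\W:=\Lambda^rV^*\otimes H^0(X,L).
\]
For $T\in\W$ we write $|T|$ for the pointwise norm on $X$, and $\|T\|$ for the $C^1$ norm. The space $\PP(\W)$ parametrizes the vortices on $L$ of the ${\rm U}(1)$ GLSM with target $\Lambda^rV^*$ \cite{BapK}; we use only this algebraic description. It is also the space in which Gieseker \cite{Gie} constructed moduli of bundles, and in which Wang \cite{Wan} studied balanced metrics.

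Call $T$ \emph{regular} if it is nowhere zero and decomposable at each point of $X$. It then defines a holomorphic map $f_T$ from $X$ to the Grassmannian ${\rm Gr}$ of $r$-dimensional quotients of $V$. Hence it defines a quotient bundle $Q_T$ of $V\otimes\cO_X$, with $\det Q_T=L$, and a quotient metric $h_T$. Let $P_T:X\to{\rm End}\,V$ be the orthogonal projection onto the complement of the kernel of $V\to Q_T$. Then $(Q_T,h_T)$ is the image of $P_T$, with Chern connection $P_T\circ\rd$ and curvature $P_T\,\rd P_T\wedge\rd P_T$. Consequently
\begin{equation}\label{weight}
|K(h_T)|+|\rd P_T|^2\le Cw_T,\qquad w_T:=1+\frac{|\nabla T|^2}{|T|^2}.
\end{equation}
From now on $C$ stands for a positive constant that may change at each occurrence. It depends only on the fixed data, and never on the point of $\M$ or of $\W$.

Call a regular $T$ \emph{stable} if $Q_T$ is slope stable. Each $x\in\M$ has preferred stable tensors. Give $\cE_x(m)$ its HYM metric $h$ with determinant $h_L$, and choose an isometry of $V$ with $H^0(\cE_x(m))$, equipped with its $L^2$ product. If $\ev:V\otimes\cO_X\to\cE_x(m)$ is the evaluation map, we say that $T=\Lambda^r\ev$ is \emph{adapted} to $x$. Let $\cK\subset\W$ be the closure of the set of all adapted tensors.

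The purpose of this section is to prove the following.

\begin{theorem}\label{thm:est}
The set $\cK$ is compact. There are constants $a,\sigma_0>0$, and a function $v$ on the stable tensors in the closed $\sigma_0$-neighbourhood $\cU$ of $\cK$, such that
\begin{enumerate}
\item[{\rm(i)}] along any holomorphic family of stable tensors in $\cU$ over a Riemann surface, $v$ is continuous and $\Omega\le\ddc v$;
\item[{\rm(ii)}] if $T$ is adapted, $T'$ is stable and $\|T'-T\|\le\sigma_0$, then
\[
v(T')\le v(T)+C\|T'-T\|^a .
\]
\end{enumerate}
\end{theorem}

The inequality in (ii) is one-sided, and is asserted only at adapted tensors. For this reason it can be proved with a trial metric, and we never need to estimate the HYM metric of $Q_{T'}$.

\subsection{Adapted tensors}

\begin{lemma}\label{lem:sections}
For $x\in\M$, a holomorphic section $s$ of $\cE_x(m)$ and a real Lipschitz function $\psi$,
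\[
\sup_X|s|\le C\|s\|_{L^2},\qquad \int_X\psi^2|\nabla s|^2\le C\int_X(\psi^2+|\rd\psi|^2)|s|^2 .
\]
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula and (\ref{HYM}) give $\nabla^*\nabla s=cs$, with $c$ independent of $x$. Hence $\Delta|s|^2\ge-C|s|^2$, and the first estimate is the mean value inequality on $X$. For the second, pair the equation with $\psi^2s$ and integrate by parts.
\end{proof}

Limits of orthonormal bases of sections are also the main tool for comparing compactifications in \cite{LiJ,GSTW}. We need only the following property of such limits.

\begin{lemma}\label{lem:codim}
If $m$ is large enough, then $\cK$ is compact, and the zero set of every $T\in\cK$ has codimension at least two.
\end{lemma}

\begin{proof}
The set $\cK$ is bounded by Lemma~\ref{lem:sections}. Let $T_i\to T$, with $T_i$ adapted to $x_i$. We may assume that $x_i\to(A,\cC)$ as in Theorem~\ref{thm:GSTW}(iii). The orthonormal sections defining $T_i$ are uniformly bounded, so along a subsequence they converge smoothly on $X\setminus Z$. Their limits are orthonormal by dominated convergence, and they extend across $Z$ because $\cE_A$ is reflexive. Thus $V$ embeds in $H^0(\cE_A(m))$, and outside $Z$ the tensor $T$ vanishes exactly where $V$ fails to generate $\cE_A(m)$.

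Suppose that this happens along an irreducible divisor $D$. Since $\cE_A(m_0)$ is globally generated, it has a section $s$ whose value at a general point of $D$ lies outside the image of $V\otimes\cO_X(m_0-m)$. Then $fs\notin V$ for each form $f$ of degree $m-m_0$ that does not vanish identically on $D$. A general linear projection maps $D$ onto $\PP^{n-1}$, so
\[
\chi(\cE_A(m))-\chi(E(m))=h^0(\cE_A(m))-\dim V\ge\binom{m-m_0+n-1}{n-1}.
\]
But $\cE_A$ and $E$ have the same rank and first Chern class, and the $\cE_A$ form a bounded family. The left-hand side is therefore one of finitely many polynomials in $m$ of degree at most $n-2$. We choose $m$ so large that the inequality fails for all of them.
\end{proof}

\subsection{A potential from the resultant}

Let $\Res(f_0,f_1,l_1,\ldots,l_{n-1})$ be the mixed resultant of two sections $f_0,f_1$ of $L$ and $n-1$ linear forms $l_j$ on $\PP^{n'}$. It is a polynomial which vanishes precisely when these $n+1$ sections have a common zero on $X$ \cite[Chapter~3]{GKZ}. For $\alpha_0,\alpha_1\in\Lambda^rV$, define
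\[
\Res_T(\alpha,l):=\Res(\alpha_0\cdot T,\alpha_1\cdot T,l_1,\ldots,l_{n-1}),\qquad u(T):=\EE\log|\Res_T|^2 .
\]
Here $\EE$ is the mean over independent $\alpha_i$ and $l_j$, each uniformly distributed in the unit ball of its space. We write $X_l$ for the linear section $X\cap\{l_1=\cdots=l_{n-1}=0\}$, which is almost surely a smooth connected curve, and $\omega_\FS$ for the Fubini--Study form of $\PP^{n'}$.

\begin{lemma}\label{lem:res}
If $\sigma_0$ is small, there are constants $b\in(0,1)$ and $C_0>0$ such that
\begin{enumerate}
\item[{\rm(i)}] $|u(T)-u(T')|\le C\|T-T'\|^b$ for $T,T'\in\cU$;
\item[{\rm(ii)}] $\int_Xw_T|T|^{-b}\le C$ for $T\in\cU$;
\item[{\rm(iii)}] $\int_X\kappa(h_T)\wedge\omega^{n-1}\le C_0\,\ddc u$ along any holomorphic family of regular tensors in $\cU$ over a Riemann surface $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $T\in\cK$, a general $X_l$ misses the zeros of $T$ by Lemma~\ref{lem:codim}. Two general sections $\alpha_i\cdot T$ then have no common zero on $X_l$, so $\Res_T$ is a nonzero polynomial. Its coefficients are polynomials in $T$. Hence its norm is bounded below on $\cU$, if $\sigma_0$ is small. The sublevel set estimate for polynomials of bounded degree \cite{CarWri} now provides $b\in(0,1)$ with
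\begin{equation}\label{sublevel}
{\rm Prob}\big(|\Res_T|\le\delta\big)\le C\delta^{2b}\qquad(T\in\cU,\ \delta>0).
\end{equation}
In particular $\EE|\Res_T|^{-b}\le C$. Part (i) follows, because
\[
|\log p-\log p'|\le b^{-1}|p-p'|^b\min(p,p')^{-b}\qquad(p,p'>0).
\]

For (ii), suppose that $|T|\le\delta$ at some point of $X_l$. As $L$ is globally generated, we can make both sections $\alpha_i\cdot T$ vanish there by subtracting sections of norm at most $C\delta$. Therefore $|\Res_T(\alpha,l)|\le C\delta$ for all $\alpha_i$ in the unit ball. By (\ref{sublevel}), the curve $X_l$ meets $\{|T|\le\delta\}$ with probability at most $C\delta^{2b}$.

Let $\beta:=\ddc|T|^2+|T|^2\theta$. This is a semipositive $(1,1)$-form whose trace is a constant multiple of $|\nabla T|^2$. The Cauchy--Schwarz inequality gives
\[
\theta+\ddc\log(|T|^2+\delta^2)\ge\frac{\delta^2\beta}{(|T|^2+\delta^2)^2}.
\]
Integrating over a smooth $X_l$, we see that the integral of $\omega+\delta^{-2}\beta$ over $X_l\cap\{|T|\le\delta\}$ is at most $C$. Now average over $l$, using Crofton's formula $\EE[X_l]=\omega_\FS^{n-1}$. This gives
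\[
\int_{\{|T|\le\delta\}}\big(1+\delta^{-2}|\nabla T|^2\big)\le C\delta^{2b}.
\]
The shell $\{\delta/2<|T|\le\delta\}$ thus contributes at most $C\delta^b$ to the integral in (ii), and we sum over dyadic values of $\delta$.

For (iii), let $f:X\times S\to{\rm Gr}$ be the map defined by the family, and let $\omega_{\rm Gr}$ be the Pl\"ucker form. The form $\kappa(h_T)$ is the pullback of a fixed smooth real $(2,2)$-form on ${\rm Gr}$. Hence
\[
\kappa(h_T)\wedge\omega^{n-1}\le C\,f^*\omega_{\rm Gr}^2\wedge\omega_\FS^{n-1}
\]
as measures on $X\times S$. For almost all $(\alpha,l)$, the equations $\alpha_0\cdot T=\alpha_1\cdot T=0$ cut out a discrete subset of $X_l\times S$ transversally. By Crofton's formula, the mean of its counting measure is $f^*\omega_{\rm Gr}^2\wedge\omega_\FS^{n-1}$. The projection of this discrete set to $S$ is the zero set of the holomorphic function $\Res_T(\alpha,l)$. At most $\deg L|_{X_l}$ points lie over each zero, because the two sections cannot both vanish identically on $X_l$. By the Poincar\'e--Lelong formula, the projected counting measure is at most $(\deg L|_{X_l})\,\ddc\log|\Res_T(\alpha,l)|^2$. Taking the mean proves (iii).
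\end{proof}

\subsection{A trial metric}

For stable $T$, with HYM metric $h$ on $Q_T$, define
\begin{equation}\label{Phi}
\Phi(T):=\cD(h,h_T)=\min_{h'}\cD(h',h_T),\qquad v:=C_0u+\Phi .
\end{equation}
By (\ref{Omega}) and Proposition~\ref{prop:Don}(iii), $\Omega=\int_X\kappa(h_T)\wedge\omega^{n-1}+\ddc\Phi$. So Lemma~\ref{lem:res} proves Theorem~\ref{thm:est}(i), and reduces (ii) to the corresponding inequality for $\Phi$.

For the rest of this section $T$ is adapted. Consider the Gram matrix $G:=\ev^*\ev:X\to{\rm End}\,V$, where the adjoint is taken with respect to $h$. It satisfies $G=P_TGP_T$, and $0\le G\le C$ by Lemma~\ref{lem:sections}. On the image of $P_T$ we have $h=h_TG$ and $\det G=|T|^2$. Hence
\begin{equation}\label{Gram}
C^{-1}|T|^2\le G\le C\quad\text{on the image of }P_T .
\end{equation}
So $h$ can degenerate relative to $h_T$ only where $|T|$ is small. We first check that this degeneracy can be removed at little cost.

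\begin{lemma}\label{lem:trunc}
For $0<\eps<1$, the metric $h^\eps:=h+\eps h_T$ satisfies $\cD(h^\eps,h)\le C\eps^{b/2}$.
\end{lemma}

\begin{proof}
We have $h^\eps=h\re^s$ with $s=\log(1+\eps G^{-1})$. This endomorphism is nonnegative, and self-adjoint for both metrics. Write $K(h)=\lambda_m\,\mathrm{id}$, where $\lambda_m\ge0$ because $Q_T$ is globally generated. By (\ref{Taylor}) and Proposition~\ref{prop:Don}(ii),
\[
\cD(h^\eps,h)\le c_n\int_0^1\!\!\int_X|\bar\partial s|^2_{h\re^{ts}}\,\rd t=\int_X\tr\big((K(h^\eps)-\lambda_m)s\big).
\]
Now $h^\eps$ is the metric induced on the diagonal of $Q_T\oplus Q_T$ by $h\oplus\eps h_T$. Curvature decreases in holomorphic subbundles, so for each vector $e$
\[
h^\eps(K(h^\eps)e,e)\le\lambda_mh(e,e)+\eps h_T(K(h_T)e,e)\le\big(\lambda_m+|K(h_T)|\big)h^\eps(e,e).
\]
By (\ref{weight}), the integrand above is therefore at most $Cw_T\tr s$. By (\ref{Gram}),
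\[
\tr s\le r\log\big(1+C\eps|T|^{-2}\big)\le C\eps^{b/2}|T|^{-b}.
\]
Lemma~\ref{lem:res}(ii) finishes the proof.
\end{proof}

For any regular $T'$, the Hermitian form $G+\eps$ restricts to a metric on the image of $P_{T'}$, that is, on $Q_{T'}$. This is our trial metric. Let $I_\eps(T')$ be the value of $\cD(\,\cdot\,,h_{T'})$ at it. For $T'=T$ the trial metric is $h^\eps$.

\begin{lemma}\label{lem:transplant}
If $\sigma_0$ is small, there is a constant $k\ge1$ such that, for all regular $T'$ with $\sigma:=\|T'-T\|\le\sigma_0$,
\[
|I_\eps(T')-I_\eps(T)|\le C\eps^{-k}\sigma^{b/4}.
\]
\end{lemma}

\begin{proof}
Put $P=P_T$ and $P'=P_{T'}$. The trial metric is $h_{T'}\re^{s'}$ with $s'=P'\log(P'GP'+\eps)$. Inserting the connection and curvature of $h_{T'}$ into (\ref{Taylor}), we find
\[
I_\eps(T')=\int_Xq_\eps(P',G;\rd P',\rd G),
\]
where $q_\eps$ is a universal quadratic form in its last two arguments. Its coefficients are built from $P'$ and from the logarithm, the differential of the logarithm, and the powers with exponent in $[-1,1]$, of the matrix $P'GP'+\eps$. The spectrum of this matrix lies in $[\eps,C]$. Hence the coefficients, and their first derivatives with respect to the projection $P'$, are bounded by $C\eps^{-k}$ for a fixed $k$.

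Let $\delta=\sigma^{1/4}$. We may assume that $0<\sigma\le\delta/2$. Since $|\rd G|\le C|\nabla\ev|$, Lemma~\ref{lem:sections} gives $\int_X|\rd G|^2\le C$. The projection $P_T$ is a smooth function of the value of $T$, homogeneous of degree zero. So on $\{|T|\ge\delta\}$,
\[
|P-P'|\le C\sigma\delta^{-1},\qquad|\rd P-\rd P'|\le C\sigma\delta^{-2},\qquad|\rd P|+|\rd P'|\le C\delta^{-1}.
\]
This region therefore contributes at most $C\eps^{-k}\sigma\delta^{-3}=C\eps^{-k}\sigma^{1/4}$ to the difference.

On $\{|T|<\delta\}$ we estimate the two integrals separately. Here $|T'|<2\delta$, so (\ref{weight}) and Lemma~\ref{lem:res}(ii) give
\[
\int_{\{|T|<\delta\}}\big(|\rd P|^2+|\rd P'|^2\big)\le C\delta^b .
\]
Apply Lemma~\ref{lem:sections} with $\psi=\min\{1,\max\{0,2-|T|/\delta\}\}$. Since $\psi^2+|\rd\psi|^2\le Cw_T$ almost everywhere, we obtain
\[
\int_{\{|T|<\delta\}}|\rd G|^2\le C\int_{\{|T|\le2\delta\}}w_T\le C\delta^b .
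\]
So this region contributes at most $C\eps^{-k}\sigma^{b/4}$.
\end{proof}

By Proposition~\ref{prop:Don}(i), $I_\eps(T)=\cD(h^\eps,h)+\Phi(T)$. If $T'$ is stable, then $\Phi(T')\le I_\eps(T')$ by (\ref{Phi}). The last two lemmas therefore give
\[
\Phi(T')-\Phi(T)\le C\eps^{-k}\sigma^{b/4}+C\eps^{b/2}.
\]
Choosing $\eps=\sigma^{b/(8k)}$ bounds the right-hand side by $C\sigma^a$, with $a=b^2/(16k)$. Theorem~\ref{thm:est} is proved.

\section{$L^2$ geometry near the boundary}\label{sec:geom}

Let $\N$ be any smooth, connected, locally closed algebraic subvariety of $\M$, for example a component of the smooth locus $\M_{\rm reg}$. We may assume that $\dim\N>0$. The $L^2$ metric makes $\N$ a K\"ahler manifold. We denote its Riemannian distance by $d_\N$ and its completion by $\Nh$, and note that $d\le d_\N$ on $\N$.

\subsection{Finiteness of the diameter}

Our first goal is the following.

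\begin{theorem}\label{thm:compact}
$\Nh$ is compact. In particular, $\N$ has finite diameter.
\end{theorem}

To apply Theorem~\ref{thm:est}, we must lift small disks in $\N$ to small curves in $\W$ through a prescribed adapted tensor. This is possible on a compactification over which the closures of the ${\rm GL}(V)$-orbits vary continuously, as in the construction of Hilbert and Chow quotients \cite{Kap}.

\begin{lemma}\label{lem:model}
There are a dense Zariski open set $\N^\circ\subset\N$, a smooth projective compactification $Y$ of $\N^\circ$, and an irreducible closed subvariety $R\subset Y\times\W$ such that
\begin{enumerate}
\item[{\rm(i)}] the inclusion of $\N^\circ$ extends to a holomorphic map $\pi:Y\to\Mb$;
\item[{\rm(ii)}] all fibres of $R\to Y$ have dimension at most $e:=\dim R-\dim Y$;
\item[{\rm(iii)}] the set $R^\circ:=\{(x,T)\in R: x\in\N^\circ,\ T\text{ stable}\}$ is Zariski open in $R$, and $Q_T\cong\cE_x(m)$ at all of its points;
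\item[{\rm(iv)}] $(x,T)\in R^\circ$ whenever $x\in\N^\circ$ and $T$ is adapted to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider pairs consisting of $x\in\N$ and an isomorphism $V\cong H^0(\cE_x(m))$ up to scale. They form a principal ${\rm PGL}(V)$-bundle over $\N$ \cite[\S4.3]{HuyLeh}, hence an irreducible variety. Taking $\Lambda^r$ of the evaluation map defines a morphism from this variety to $\N\times\PP(\W)$. Let $R_0$ be the closure of the image. It is flat over some dense open $\N^\circ\subset\N$, and so defines a morphism from $\N^\circ$ to the Hilbert scheme of $\PP(\W)$.

Choose a smooth projective compactification $Y$ of $\N^\circ$ to which this morphism and the inclusion in $\M^{\rm G}$ both extend. Then (i) follows from Theorem~\ref{thm:GSTW}(i). The closure of $R_0|_{\N^\circ}$ in $Y\times\PP(\W)$ is contained in the pullback of the universal flat family, so none of its fibres has larger dimension than the general one. Let $R$ be its affine cone. This gives (ii).

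Pointwise decomposability is a closed condition, so it holds throughout $R$. Nonvanishing on $X$ and slope stability are Zariski open conditions, so $R^\circ$ is Zariski open. The classifying morphism of the family $Q_T(-m)$ on $R^\circ$ agrees with the projection to $\N^\circ$ on a dense subset, hence everywhere. This proves (iii), and (iv) holds by construction.
\end{proof}

Fix a K\"ahler metric on $Y$, with distance $d_Y$, and let $\DD_\rho=\{t\in\CC:|t|<\rho\}$. By the \emph{area} of a holomorphic disk $\gamma$ in $Y$ we mean the integral of $\gamma^*\Omega$ over $\gamma^{-1}(\N^\circ)$.

\begin{proposition}\label{prop:area}
There are $a_1,\rho_0>0$ with the following property. If $\gamma:\DD_1\to Y$ is holomorphic, $|\gamma'|\le1$ and $\gamma(0)\in\N^\circ$, then $\gamma|_{\DD_\rho}$ has area at most $C\rho^{a_1}$ for all $\rho\le\rho_0$.
\end{proposition}

\begin{proof}
Let $q_0$ be a point of the compact set $R\cap(Y\times\cK)$. By Lemma~\ref{lem:model}(ii), there is a linear map $\zeta:\W\to\CC^e$ such that $q_0$ is isolated in its fibre under
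\[
p:R\to Y\times\CC^e,\qquad p(y,T)=(y,\zeta(T)).
\]
Hence $p$ restricts to a proper finite map $\cV\to\cB$ between small neighbourhoods of $q_0$ and $p(q_0)$. Each linear coordinate of $\W$ satisfies on $\cV$ a monic polynomial equation whose coefficients are holomorphic on $\cB$. We take $\cB$ so small that $\pi$ maps its projection to $Y$ into a set $U$ as in Proposition~\ref{prop:loc}, with potential $\varphi$. Cover $R\cap(Y\times\cK)$ by finitely many sets of the form $\cV\cap p^{-1}(\cB')$ with $\cB'\Subset\cB$. Let $D$ bound the degrees of the monic equations involved.

Let $T$ be adapted to $x=\gamma(0)$, and choose a set of this cover containing $(x,T)$. If $\rho_0$ is small, then $t\mapsto(\gamma(t),\zeta(T))$ maps $\DD_{4\rho}$ into a fixed compact subset of $\cB$. The analytic set
\[
\{(t,q)\in\DD_{4\rho}\times\cV:\ p(q)=(\gamma(t),\zeta(T))\}
\]
is proper and finite over $\DD_{4\rho}$. It is locally defined by $\dim R$ equations in a space of pure dimension $\dim R+1$, so all its irreducible components are curves. Let $S$ be the normalization of a component through $(0,(x,T))$, and let $s_0\in S$ lie over this point. We obtain a proper surjection $t:S\to\DD_{4\rho}$ and a holomorphic map $s\mapsto T_s\in\W$ with $T_{s_0}=T$.

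Along $S$, the coefficients of the monic equations differ from their values at $s_0$ by at most $C\rho$. Each coordinate of $T_s$ therefore lies within $C\rho^{1/D}$ of one of the at most $D$ roots of its equation at $s_0$. Since $S$ is connected,
\[
\|T_s-T\|\le C\rho^{1/D}\quad\text{for all }s\in S,
\]
and this is less than $\sigma_0$ if $\rho_0$ is small. The point $s_0$ maps to $R^\circ$, so the set $S_{\rm bad}$ of points that do not is discrete. By Theorem~\ref{thm:est}(ii), with $a_1=a/D$,
\begin{equation}\label{vbound}
v(T_s)\le v(T)+C\rho^{a_1}\quad\text{on }S\setminus S_{\rm bad}.
\end{equation}

Choose $\rho'\in(2\rho,3\rho)$ such that the circle $|t|=\rho'$ avoids $t(S_{\rm bad})$. The function $\varphi\circ\gamma$ is bounded, and it is smooth and subharmonic on the complement of a discrete set which misses $0$ and this circle. It therefore extends subharmonically. Let $H$ be the harmonic function on $\DD_{\rho'}$ with the same boundary values, and consider
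\[
s\longmapsto v(T_s)-\varphi(\gamma(t(s)))+H(t(s))
\]
on $t^{-1}(\overline{\DD}_{\rho'})\setminus S_{\rm bad}$. It is subharmonic in the interior, by Theorem~\ref{thm:est}(i) and Lemma~\ref{lem:model}(iii). It is bounded above by (\ref{vbound}), so the finitely many omitted points are removable. On the boundary it equals $v(T_s)$. The maximum principle, applied at $s_0$, and (\ref{vbound}) give
\[
H(0)-\varphi(x)\le C\rho^{a_1}.
\]
By Jensen's formula the left-hand side is $2\int_{\DD_{\rho'}}\log(\rho'/|t|)\,\ddc(\varphi\circ\gamma)$. This is at least $2\log2$ times the area of $\gamma|_{\DD_\rho}$.
\end{proof}

We pass from areas to lengths by averaging over radial paths. The principle that H\"older bounds on a K\"ahler potential give H\"older bounds on distance appears in \cite{LiY}; see also \cite{GGZ}.

\begin{corollary}\label{cor:holder}
If $x,x'\in\N^\circ$ and $d_Y(x,x')$ is below a fixed positive constant, then $d_\N(x,x')\le C\,d_Y(x,x')^{a_1/2}$.
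\end{corollary}

\begin{proof}
We work in the interior of one of finitely many coordinate charts of $Y$. These are scaled so that the disks $\gamma(t)=x+tz$, with $z$ a unit vector, satisfy the hypotheses of Proposition~\ref{prop:area}. Write $\gamma^*\Omega=\Lambda(t)\,\frac{\ri}{2}\rd t\wedge\rd\bar t$. By the Cauchy--Schwarz inequality, for small $\rho$,
\[
\int_0^{2\pi}\!\!\int_{\rho}^{2\rho}\Lambda(s\re^{\ri\vartheta})^{1/2}\,\rd s\,\rd\vartheta\le(2\pi\log2)^{1/2}\Big(\int_{\DD_{2\rho}}\gamma^*\Omega\Big)^{1/2}\le C\rho^{a_1/2}.
\]
Sum this over the radii $\rho,\rho/2,\rho/4,\ldots$, and average over $z$. We find that the real segments from $x$ to the sphere of radius $2\rho$ about $x$ have mean $L^2$ length at most $C\rho^{a_1/2}$. Almost all of them lie in $\N^\circ$, since each disk meets $Y\setminus\N^\circ$ in a discrete set. The same bound then holds for the mean length of the segment $[x,y]$, as $y$ ranges over the ball $B(x,2\rho)$.

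Take $\rho=|x-x'|$. The ball $B(x,\rho)$ occupies a fixed fraction of both $B(x,2\rho)$ and $B(x',2\rho)$. It therefore contains a point $y$ such that $[x,y]$ and $[x',y]$ lie in $\N^\circ$ and have total length at most $C\rho^{a_1/2}$.
\end{proof}

By Corollary~\ref{cor:holder}, the inclusion of $\N^\circ$ in $\Nh$ extends to a H\"older continuous map
\begin{equation}\label{j}
j:Y\to\Nh .
\end{equation}
Its image is compact and dense, so $j$ is surjective. This proves Theorem~\ref{thm:compact}.

\subsection{The completion of a smooth subvariety}

Let $\Nb=\pi(Y)$ be the closure of $\N$ in $\Mb$. It is an irreducible analytic subset, and its normalization $\Nb^\nu$ contains $\N$ as a dense open subset.

\begin{theorem}\label{thm:N}
The identity of $\N$ extends to a homeomorphism $\Nb^\nu\to\Nh$. In particular, the completion of the Riemannian manifold $\M_{\rm reg}$, taken component by component, is homeomorphic to the normalization $\Mb^\nu$ of $\Mb$.
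\end{theorem}

We must compare the identifications made by $j$ with those made by $\pi$. One direction follows from the localization formula.

\begin{lemma}\label{lem:collapse}
The map $j$ is constant on each connected component of each fibre of $\pi$.
\end{lemma}

\begin{proof}
The fibre $\pi^{-1}(\xi)$ is projective, so any two points of one of its components are joined by a chain of irreducible curves in it. It therefore suffices to take a holomorphic map $\gamma$ from a neighbourhood of $\overline{\DD}_1$ to $\pi^{-1}(\xi)$, with image in a coordinate chart of $Y$, and to show that $j\circ\gamma$ is constant near $0$.

Choose translates $\gamma_i=\gamma+z_i$ with $z_i\to0$ and $\gamma_i(0)\in\N^\circ$. Then $\pi\circ\gamma_i\to\xi$ uniformly on $\overline{\DD}_1$. By Proposition~\ref{prop:loc}(ii), the potentials $\varphi\circ\gamma_i$, each defined outside a finite set, converge uniformly to a constant. By Jensen's formula, the area of $\gamma_i|_{\DD_{1/2}}$ tends to zero. For $s_1,s_2\in[-\frac14,\frac14]$, integration along horizontal segments and the Cauchy--Schwarz inequality give
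\[
\int_{-1/4}^{1/4}d_\N\big(\gamma_i(s_1+\ri y),\gamma_i(s_2+\ri y)\big)\,\rd y\le C\Big(\int_{\DD_{1/2}}\gamma_i^*\Omega\Big)^{1/2}\longrightarrow0 .
\]
Since $j$ is uniformly continuous, $j\circ\gamma$ is constant on each horizontal segment of the square $[-\frac14,\frac14]^2$. The same argument applies to vertical segments.
\end{proof}

The other direction is the elementary observation that $L^2$ length controls both the connection and its Chern--Weil form; compare \cite{Don89}.

\begin{lemma}\label{lem:separate}
Suppose that $x_i,x_i'\in\M$ converge in $\Mb$ to $\xi$ and $\xi'$, and that $d(x_i,x_i')\to0$. Then $\xi=\xi'$.
\end{lemma}

\begin{proof}
Write $\xi=(A,\cC)$ and $\xi'=(A',\cC')$, with singular sets $Z$ and $Z'$. Choose convergent representatives $A_i$ and $A_i'$ as in Theorem~\ref{thm:GSTW}(iii). By (\ref{dist}), there are unitary gauge transformations $g_i$ with $g_i^*A_i'-A_i\to0$ in $L^2_{\rm loc}(X\setminus(Z\cup Z'))$. They are thus locally bounded in $W^{1,2}$, and a subsequence converges weakly and almost everywhere. The limit is unitary, and is parallel with respect to $A$ and $A'$, so it is smooth. By reflexivity it extends to an isomorphism $\cE_A\cong\cE_{A'}$. Moreover $\kappa(A)=\kappa(A')$.

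Along a path of HYM connections, $\|F_{A_t}\|_{L^2}$ is a constant fixed by the topology, and $\frac{\rd}{\rd t}\kappa(A_t)=\frac1{4\pi^2}\,\rd\tr(\dot A_t\wedge F_{A_t}^\circ)$. Hence for each smooth $(2n-4)$-form $\eta$,
\[
\Big|\int_X\big(\kappa(A_i)-\kappa(A_i')\big)\wedge\eta\Big|\le C\|\rd\eta\|_{C^0}\,d(x_i,x_i').
\]
In the limit, $\kappa(A)+[\cC]=\kappa(A')+[\cC']$. Thus $\cC=\cC'$, and so $\xi=\xi'$.
\end{proof}

We can now prove Theorem~\ref{thm:N}. The map $\pi$ lifts to a proper bimeromorphic map $Y\to\Nb^\nu$, whose fibres are connected by Zariski's main theorem. By Lemma~\ref{lem:collapse}, $j$ descends to a continuous surjection $\Nb^\nu\to\Nh$. It is the identity on $\N^\circ$, hence on $\N$.

Suppose that $\eta,\eta'\in\Nb^\nu$ have the same image. Choose $x_i\to\eta$ and $x_i'\to\eta'$ in $\N$. Then $x_i$ and $x_i'$ are joined by paths in $\N$ whose lengths tend to zero. A subsequence of these paths converges, in the Hausdorff topology of the compact metrizable space $\Nb^\nu$, to a connected set containing $\eta$ and $\eta'$. By Lemma~\ref{lem:separate}, this set lies over a single point of $\Mb$. The fibres of a normalization are finite, so $\eta=\eta'$. Our map is thus a continuous bijection of compact Hausdorff spaces, which proves the first assertion. The second follows because the closures of the components of $\M_{\rm reg}$ are the irreducible components of $\Mb$.

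\subsection{The completion of $\M$}

Let $\Mh$ be the completion of $(\M,d)$, where paths may now pass through singular points of $\M$. Points at infinite distance are understood to lie in different components. By a \emph{local component} of $\M$ at $\xi\in\Mb$ we mean an element of $\varprojlim\pi_0(U\cap\M)$, where $U$ ranges over the open neighbourhoods of $\xi$.

\begin{theorem}\label{thm:M}
The distance $d$ induces the usual topology on $\M$, the space $\Mh$ is compact, and each connected component of $\M$ has finite diameter. The identity of $\M$ extends to a continuous surjection
\[
\varpi:\Mh\to\Mb
\]
with finite fibres, and $\varpi^{-1}(\xi)$ is in natural bijection with the set of local components of $\M$ at $\xi$. Thus $\varpi$ is a homeomorphism if and only if $\M$ has just one local component at each boundary point. This holds, in particular, if $\Mb$ is normal.
\end{theorem}

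\begin{proof}
Since $d\le d_\N$ on each component $\N$ of $\M_{\rm reg}$, Theorem~\ref{thm:N} gives a continuous map $\iota:\Mb^\nu\to\Mh$. Suppose that $\eta\in\Nb^\nu$ lies over $x\in\M$, and choose $y\in Y$ over $\eta$. Near $y$, the map $\pi$ is a holomorphic map to $\M$, so the pullback of $\Omega$ is smooth and $\pi$ is Lipschitz for $d$. Approaching $y$ from $\N^\circ$, we see that $\iota(\eta)=x$. The image of $\iota$ is therefore compact and contains $\M$. Hence $\iota$ is surjective and $\Mh$ is compact.

By Lemma~\ref{lem:separate} and the compactness of $\Mb$, the inclusion $(\M,d)\to\Mb$ is uniformly continuous. Let $\varpi$ be its extension. Then $\varpi\circ\iota$ is the normalization map, so $\varpi$ is surjective with finite fibres. By the previous paragraph $\varpi$ is bijective over $\M$. Being a closed map, it is a homeomorphism over $\M$. It follows that $d$ is finite on each connected component of $\M$, and it is bounded there by compactness.

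For $\eta\in\Mh$ and $\eps>0$, the set $B(\eta,\eps)\cap\M$ is connected. Indeed, any two of its points can be joined to one point of $\M$ sufficiently close to $\eta$ by almost minimizing paths, and these stay in the ball. If $\varpi^{-1}(\xi)=\{\eta_1,\ldots,\eta_k\}$, then the balls $B(\eta_i,\eps)$ are disjoint for small $\eps$. By compactness, their unions and the sets $\varpi^{-1}(U)$ are two bases of neighbourhoods of this fibre. The inverse limit of $\pi_0(U\cap\M)$ is therefore $\{\eta_1,\ldots,\eta_k\}$. Finally, if $\Mb$ is normal then $\varpi\circ\iota$ is bijective, and hence so is $\varpi$.
\end{proof}

\section{Instantons on algebraic surfaces}\label{sec:surf}

We end by returning to four dimensions. For $n=2$, equations (\ref{HYM}) say that $F_A^\circ$ is anti-self-dual, and $\Mb$ is the closure of $\M$ in Uhlenbeck's space of ideal instantons. The case of trivial $\cJ$ is that of ${\rm SU}(r)$ instantons.

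\begin{corollary}\label{cor:GPD}
Let $X$ be any projective surface with a Hodge metric, and let the rank and Chern classes be arbitrary. Then each component of the moduli space of irreducible instantons has finite diameter, and its smooth locus has finite volume.
\end{corollary}

\begin{proof}
After rescaling the metric, its class is very ample, and the statement about the diameter is part of Theorem~\ref{thm:M}. Locally on $Y$, the potential of Proposition~\ref{prop:loc} extends from $\N^\circ$ as a bounded plurisubharmonic function. Hence $\int_{\N^\circ}\Omega^{\dim\N}$ is finite by the Chern--Levine--Nirenberg inequality.
\end{proof}

Finiteness of the volume can also be deduced from \cite{BisSch}; it is the diameter that requires the estimates above. Next we give a class of examples in which Donaldson's conjecture on the completion holds exactly as stated.

\begin{corollary}
Suppose that $n=2$, that $r$ is coprime to $c_1(E)\cdot[\omega]$, and that the canonical bundle of $X$ is trivial or has negative degree. Then $\M$ is smooth, and its $L^2$ completion is homeomorphic to its Uhlenbeck compactification.
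\end{corollary}

\begin{proof}
Every semistable sheaf with these invariants is slope stable, and its trace-free ${\rm Ext}^2$ vanishes by Serre duality. So the Gieseker moduli space is smooth, and $\M^{\rm G}$ is a union of its components. The map $\M^{\rm G}\to\Mb$ sends $\cF$ to the pair formed by $\cF^{\vee\vee}$ and the cycle of $\cF^{\vee\vee}/\cF$ \cite{LiJ,GSTW}. Its fibres are parametrized by products of punctual Quot schemes, which are irreducible \cite{EllLeh}. The preimage of a connected open set $U\subset\Mb$ is therefore a connected manifold. The set $U\cap\M$ is the complement in it of a proper analytic subset, and so is connected. Theorem~\ref{thm:M} now applies.
\end{proof}

Some hypothesis is needed here. Let $X=\Sigma_1\times\Sigma_2$ be a product of curves of genus at least two, and let $E$ be the trivial ${\rm SU}(2)$ bundle. Then $\M$ is the space of irreducible representations of $\pi_1(\Sigma_1)\times\pi_1(\Sigma_2)$ in ${\rm SU}(2)$, up to conjugation. The images of the two factors commute and are not both Abelian. So one factor acts irreducibly and the other centrally, and the two possibilities divide $\M$ into disjoint closed sets. Each $\pi_1(\Sigma_i)$ maps onto the free group of rank two, whose generators can be sent to noncommuting elements arbitrarily close to the identity. Both closed sets therefore accumulate at the trivial connection. Hence $\M$ has at least two local components there, and $\varpi$ is not injective.

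\end{document}
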